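\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newcommand{\Vmin}{\mathbf{V}}
\newcommand{\bbA}{{\mathbb A}}
\newcommand{\bbC}{{\mathbb C}}
\newcommand{\bbQ}{{\mathbb Q}}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\calE}{{\mathcal E}}
\newcommand{\calF}{{\mathcal F}}
\newcommand{\calM}{{\mathcal M}}
\newcommand{\calO}{{\mathcal O}}
\newcommand{\calS}{{\mathcal S}}
\newcommand{\calU}{{\mathcal U}}
\newcommand{\calV}{{\mathcal V}}
\newcommand{\calZ}{{\mathcal Z}}
\newcommand{\bfE}{\mathbf{E}}
\newcommand{\bfF}{\mathbf{F}}
\newcommand{\bfG}{\mathbf{G}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\diag}{\mathrm{diag}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
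\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}

\begin{document}

\title[Singular representations of exceptional groups]{Singular representations of exceptional groups and theta correspondences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the singular representations of the real and $p$-adic exceptional groups of relative rank at least four. Apart from the trivial and the minimal representations, and at most two further representations of each form of $\bfE_8$, they are parameterized, through exceptional theta correspondences, by the irreducible representations of groups of rank at most one. This is proved for unitary representations, and for all smooth representations of $p$-adic groups. We also obtain a global consequence for automorphic forms.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be $\bbR$ or a finite extension of $\bbQ_p$, and let $G$ be the group of $F$-points of a simply connected exceptional group of $F$-rank at least four. Such a group is built from a composition algebra $C$ over $F$. It has the type $\bfF_4$, $\bfE_6$, $\bfE_7$ or $\bfE_8$ according as the dimension of $C$ is $1$, $2$, $4$ or $8$. A larger composition algebra $C'$ gives a larger group $H$. The group $A$ of automorphisms of $C'$ fixing $C$ pointwise acts on $H$ and fixes $G$. Thus the minimal representation $\Vmin$ of $H$ is a module for $A\times G$, and it defines a theta correspondence. The pair $\bfG_2\times\bfF_4$ of Loke and Savin \cite{LS19} is the extreme member of this family.

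One asks two things about such a correspondence: whether it is one-to-one, and which representations of $G$ it produces. The first question is the subject of \cite{LS19} and, for this family and its neighbors, of \cite{GS23}, \cite{KaS}, \cite{LS26}, \cite{Sa1} and \cite{Sa2}. For classical groups, the second was answered by Howe \cite{Ho82} and Li \cite{Li1}, \cite{Li2}: up to twists by characters, the irreducible unitary representations of low rank are the theta lifts from the smaller members of dual pairs in the stable range. Our purpose is to prove the corresponding theorem for exceptional groups.

Let $N$ be the unipotent radical of the Heisenberg parabolic subgroup of $G$. The characters of $N$ form a vector space with an invariant quartic form $q$. A smooth representation $\sigma$ of a $p$-adic group $G$ is called \emph{singular} if the twisted Jacquet module $\sigma_{N,w}$ is zero whenever $q(w)\neq0$. For unitary representations there is a spectral version of this definition, which also covers $F=\bbR$. A singular representation has a \emph{rank}, equal to $0$, $1$, $2$ or $3$. The irreducible ones of rank $0$ and $1$ are the trivial and the minimal representations. We prove that, if $G$ is not of the type $\bfE_8$, the remaining ones are in bijection with the pairs $(C',\tau)$, where $C'$ appears in the following table and $\tau$ is an irreducible representation of $A$.
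\[
\begin{array}{c|c|c|c|c|c}
G & C & C' & H & A & \text{rank}\\ \hline
\bfF_4 & F & \text{quadratic} & \bfE_6 & \{\pm1\} & 2\\
\bfF_4 & F & \text{quaternion} & \bfE_7 & C'^\times/F^\times & 3\\
\bfE_6 & \text{quadratic} & \text{quaternion} & \bfE_7 & C^1 & 2\\
\bfE_7 & \text{quaternion} & \text{octonion} & \bfE_8 & C^1 & 2
\end{array}
\]
Here $C^1$ is the group of elements of norm one. The bijection is given by theta lifting, and it matches unitary representations with unitary representations, see Theorems \ref{T:unitary} and \ref{T:smooth}. For example, the singular part of the unitary dual of the split $\bfE_7$ consists of two points and a copy of the unitary dual of $\SL_2(F)$. The representation $\sigma_X$ of $\mathrm F_{4,4}$, which enters \cite{LS19} as a space of $\SU_2$-invariants in a minimal representation, corresponds to Hamilton's quaternions and $\tau=1$. The split $\bfE_8$ has at most three irreducible singular representations. Over a number field, an automorphic representation with one singular finite component is singular at all finite places, and the representations $\tau_v$ form an automorphic family, see Theorem \ref{T:global}.

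\smallskip
Here is an outline of the proof. To $\sigma$ we attach its Fourier--Jacobi module $\calM$, which is a representation of a cover $\tilde L$ of the derived Levi factor of the Heisenberg parabolic. One more root subgroup acts on $\calM$. With this extra operator, $\calM$ retains the submodule structure of $\sigma$, because $G$ is generated by two maximal parabolic subgroups. If $\sigma$ is singular then $\calM$ lives on a hypersurface, and its generic fiber is a representation $\tau$ of $A$. The fiber visibly controls the action of a maximal parabolic subgroup of $\tilde L$, so the difficulty is to control one more $\SL_2$. We show that this $\SL_2$ acts through the Weil representation of a Heisenberg group. In rank three the Heisenberg group contains a pair of operators that come from two \emph{commuting} root subgroups of $G$. It follows that $\tau$ determines $\sigma$. To see that every $\tau$ occurs we restrict $\Vmin$ and, in the unitary case, integrate matrix coefficients. The classification of irreducible representations of $G$ is not used.

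\smallskip
The closest earlier results are the notions of rank for exceptional groups in \cite{Sal} and \cite{LS06}, the Fourier--Jacobi functor of Weissman \cite{We}, and the resulting characterizations of minimal representations, see also \cite{GS05}. Certain singular representations of groups with a Jordan parabolic subgroup, such as $\bfE_7$, are studied in \cite{DS} and \cite{KoS}. Karasiewicz and Savin \cite{KaS} determined the lifts to $p$-adic $\bfF_4$ by means of the Fourier--Jacobi functor. As far as we know, no classification beyond rank one was available. Several ideas are borrowed. The gluing of two parabolic subgroups goes back to \cite{Ho82} and \cite{KzS}, the parity argument excluding rank three to \cite{JLS}, the matrix coefficient integral to \cite{Li1}, its estimate to \cite{LS06} and \cite{LS19}, and the global argument to \cite{Ho81}.

\smallskip
Some limitations should be pointed out. If $\tau$ is not unitary, the singular representation attached to $\tau$ is a canonical constituent of the big theta lift, but it need not be a quotient. For instance, one principal series of $\PGL_2(F)$ has the trivial representation of $\bfF_4$ as its small theta lift \cite{KaS}. For $\bfE_8$ we prove the uniqueness of the representations of rank two and do not construct them. The field $\bbC$ is excluded since it has no metaplectic cover. Finally, the lifts from $\bfG_2$ to $\bfF_4$ are in general not singular, and we do not describe their image.

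\section{Exceptional groups and small orbits}

\subsection{}
Let $n$ be the norm of $C$. Let $J$ be the Jordan algebra of $3\times3$ hermitian matrices over $C$, with its determinant, its adjoint $T\mapsto T^\#$ and its trace form $\langle\cdot,\cdot\rangle$. The group $G$ contains a split group of the type $\bfF_4$, and is therefore graded by the root system $\bfF_4$. The root subgroups $U_\alpha$ are isomorphic to $F$ for long roots and to $C$ for short roots. We use Bourbaki's simple roots, so $\alpha_1$ and $\alpha_2$ are long, and we write a root as the string of its four coefficients. A star stands for all possible values. For example, $U_{01**}\cong J$ is a product of six root subgroups.

Let $P_i$ be the maximal parabolic subgroup obtained by removing $\alpha_i$, and let $P_{12}=P_1\cap P_2$. The radical $N$ of $P_1$ is a Heisenberg group with the center $Z=U_{2342}$, and
\[
P_1=(L\ltimes N)\rtimes\alpha_1^\vee(F^\times).
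\]
Here $L$ is generated by $U_{\pm\alpha_i}$ for $i=2,3,4$. It is $\Sp_6$, or a form of $\SL_6$, $\Spin_{12}$ or $\bfE_7$. The group $L\cap P_2=R\,U_{01**}$ is a maximal parabolic subgroup of $L$, with the Levi factor $R$ and an abelian radical. Fix a non-trivial character $\psi$ of $F$. The characters of $U_{01**}$ are parameterized by $T\in J$, the entries of $T$ being attached to the roots as follows:
\[
\begin{pmatrix}0122&0121&0111\\&0120&0110\\&&0100\end{pmatrix}.
\]
If $C$ is associative then $R$ contains $\SL_3(C)$, acting by $T\mapsto gT\bar g^t$. Let $L_2\subset L$ be generated by $U_{\pm\alpha_2}$ and $U_{\pm\alpha_3}$. It is $\Sp_4$, or a form of $\SL_4$, $\Spin_8$ or $\Spin_{12}$, and it is generated by the conjugates of $U_{\alpha_2}$.

\subsection{}
The group $D=U_{12**}U_{1342}Z$ is abelian and normal in $P_2$, and $D/Z$ is a Lagrangian subspace of $N/Z$. The conjugate of $N$ by the reflection in $\alpha_1$ is
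\[
N^s=D\,U_{01**}\,U_{-1000},
\]
with the center $U_{1342}$. A character of $N^s$ is an element of $F\oplus J\oplus J\oplus F$, whose coordinates refer to $Z$, $U_{12**}$, $U_{01**}$ and $U_{-1000}$. This is Freudenthal's module, see \cite[Section 2]{KaS}. Every non-zero element is conjugate, under the Levi factor, to one of the form $(1,0,T,d)$. With the usual identifications, $b\in U_{11**}\cong J$ acts by
\begin{equation}\label{E:translate}
b\cdot(1,0,T,d)=(1,\ b,\ T+b^\#,\ d+\langle T,b\rangle+\det b),
\end{equation}
and $q(1,0,T,d)=d^2+4\det T$. Define closed subsets of $J\times F$ by
\[
\Sigma_3=\{d^2+4\det T=0\},\quad \Sigma_2=\{T^\#=0,\ d=0\},\quad \Sigma_1=\{(0,0)\},\quad\Sigma_0=\emptyset.
\]
Let $\calO_2=\Sigma_2\setminus\Sigma_1$, and let $\calO_3$ be the subset of $\Sigma_3$ where $d\neq0$. We write $R_o$ for the stabilizer of a point $o$ in $R$.

\begin{lemma}\label{L:orbits}
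\begin{enumerate}[(i)]
\item The $R$-orbits in $\calO_2$ are open in $\Sigma_2$. They are represented by $o=(\lambda E_{11},0)$, $\lambda\in F^\times/n(C^\times)$. The group $R_o$ is generated by $U_{-0001}$, $U_{-0011}$, $R\cap L_2$ and a group $A_o$. Here $A_o$ consists of the matrices $\diag(z,z^{-1},1)$ if $C$ is commutative, and $\diag(z,1,1)$ if $\dim C=4$, with $z\in C^1$. It is trivial if $\dim C=8$.
\item If $C=F$, the $R$-orbits in $\calO_3$ are open in $\Sigma_3$. They correspond to the classes of ternary quadratic forms $T$ such that $-\det T$ is a non-zero square. The stabilizer of $o=(T,d)$ is $A_o=\SO(T)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The lines in $\Sigma_2$ form a flag variety of $R$. The stabilizer of the line through $E_{11}$ is $(R\cap M')U_{-0001}U_{-0011}$, where $M'$ is the Levi factor of the Heisenberg parabolic subgroup of $L$. The group $M'$ acts on $U_{0122}$ by a character, which maps $R\cap M'$ onto $n(C^\times)$. The kernel of this character is $\{\pm1\}\times\Sp_4$ if $C=F$. If $\dim C=2$ then $L=\SU(3,3)$, and the kernel is an extension of $C^1$ by $\SU(2,2)$, with the usual reading for split $C$. In the other two cases the kernel is the derived group of $M'$, which is $C^1\times L_2$ or $L_2$. Thus it is always $L_2\rtimes A_o$, and (i) follows. In (ii) we have $R=\GL_3(F)$, acting by $(T,d)\mapsto(gTg^t,d\det g)$.
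\end{proof}

\subsection{}
Assume that $C$ is associative. Let $\calE_2$ be the set of isomorphism classes, over $C$, of composition algebras $C'\supset C$ of dimension $2\dim C$. If $C=F$, let $\calE_3$ be the set of classes of quaternion algebras. Otherwise $\calE_3$ is empty. For $C'\in\calE_r$ let $J'=J\oplus J^\perp$ be its Jordan algebra, and let $\mathrm{pr}$ be the projection onto $J$. Define
\[
o\colon J^\perp\to J\times F,\qquad o(x)=(\mathrm{pr}(x^\#),\det x).
\]

\begin{lemma}\label{L:bundle}
The map $o$ restricts to a principal $A$-bundle from a dense open subset of $J^\perp$ onto one $R$-orbit $\calO(C')\subset\calO_r$. The group $A_o$ acts simply transitively on the fiber over $o$. If $r=2$, or if $r=3$ and $C=F$, then $C'\mapsto\calO(C')$ is a bijection from $\calE_r$ to the set of $R$-orbits in $\calO_r$.
\end{lemma}

\begin{proof}
If $r=2$ then $C'=C\oplus Cj$ with $j^2=\lambda$, and the class of $C'$ is determined by $\lambda$ modulo $n(C^\times)$. We have $J^\perp\cong C^3$, where $\SL_3(C)$ acts on the left and $A\cong C^1$ on the right. Moreover $x^\#=\lambda x\bar x^t$ and $\det x=0$. The fiber over $(\lambda E_{11},0)$ consists of the vectors $(z,0,0)^t$ with $z\in C^1$.

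If $r=3$ then $J^\perp$ is the space of triples $(x_1,x_2,x_3)$ of traceless quaternions. The matrix $\mathrm{pr}(x^\#)$ is the negative of their Gram matrix, and $\det x=\mathrm{tr}(x_1x_2x_3)$. The open subset is the set of bases, and $A$ is the special orthogonal group of the space of traceless quaternions.
\end{proof}

We fix $o\in\calO(C')$ as in Lemma \ref{L:orbits}, and a point $x$ above it. We identify $A_o$ with $A$ by matching $a_o$ with $a$ when $aa_ox=x$.

\section{Fourier--Jacobi modules}

\subsection{}\label{S:tools}
We work in two settings at once. In the \emph{smooth setting} $F$ is $p$-adic and a module is a smooth representation. In the \emph{unitary setting} $F$ is real or $p$-adic, a module is a unitary representation on a separable Hilbert space, and submodules are closed. The symbol $\calS(X)$ denotes $C_c^\infty(X)$ in the first setting and $L^2(X)$ in the second. We suppress modular characters, since they are trivial on unipotent groups and on the groups $A_o$. We use two standard tools, see \cite{BZ}, \cite{Ma} and \cite{MVW}.

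\smallskip
(a) Let $E$ be a vector group, normal in a group $Q$. A $Q$-module $\sigma$ is the space of sections of a sheaf, or of a measurable field of Hilbert spaces, over the dual of $E$. Suppose that the orbit $\calO$ of a character $\chi$ is open in a closed set containing the support. Then the sections supported on $\calO$ form the module induced from the \emph{fiber} $\sigma_\chi$, which is a module for the stabilizer of $\chi$. In the smooth setting the fiber is the twisted Jacquet module, and it is an exact functor.

A submodule $\tau\subset\sigma_\chi$ is transported by $Q$ to a subspace of every fiber over $\calO$. The vectors whose values over $\calO$ lie in these subspaces form a $Q$-submodule with the fiber $\tau$. It suffices to test this condition outside a closed subset of $\calO$ of measure zero. This is clear in the unitary setting. In the smooth setting it holds because the image of $hu$ in $\sigma_\chi$ is a locally constant function of $h\in Q$.

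\smallskip
(b) A module for a Heisenberg group, with a non-trivial central character, has the form $\omega\otimes\calF$, where $\omega$ is the irreducible module. A Lagrangian subspace realizes $\omega$ as $\calS(\calZ)$, where $\calZ$ is the space of its characters. If a group acts compatibly then its metaplectic cover acts on both factors, on the first by the Weil representation. An element that fixes the Lagrangian pointwise acts on $\calS(\calZ)$ as multiplication by a character of a quadratic form. Over our fields, the Weil representation of $\SL_2$ attached to a quadratic space of odd dimension does not factor through $\SL_2(F)$.

\subsection{}
Let $\psi_D$ be the character of $D$ which is $\psi$ on $Z$ and trivial on $U_{12**}U_{1342}$. Let $X$ be the set of characters of $D$ that are non-trivial on $Z$. This is the $P_{12}$-orbit of $\psi_D$. The $P_2$-orbit of $\psi_D$ is the larger open set of characters that are non-trivial on $U_{1342}Z$. For a $G$-module $\sigma$, let
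\[
\calM=\calM(\sigma)=\sigma_{\psi_D}.
\]
The stabilizer of $\psi_D$ in $P_2$ is generated by $D$, $L\cap P_2$ and $U_{-1000}$, so these groups act on $\calM$. On the other hand, the fiber of $\sigma$ at the character $\psi$ of $Z$ is $\omega\otimes\calM$, by (b) applied to $N$. Hence a two-fold cover $\tilde L$ of $L$ acts on $\calM$. On $L\cap P_2$ the two actions differ by a character. If $\calM=0$ then $Z$, and hence $G$, acts trivially on $\sigma$.

\begin{prop}\label{P:glue}
Let $\calM'\subset\calM(\sigma)$ be a submodule for $\tilde L$ and for $U_{-1000}$. Then $\calM'=\calM(\sigma')$ for a $G$-submodule $\sigma'\subset\sigma$.
\end{prop}

\begin{proof}
The group $P_{12}$ transports $\calM'$ to every fiber over $X$. Let $\sigma'$ consist of the vectors whose values over $X$ lie in these subspaces. Its fiber is $\calM'$. The subspace $\calM'$ is invariant under the stabilizer of $\psi_D$ in $P_2$, and $X$ is the complement of a closed null set in the $P_2$-orbit. Hence $\sigma'$ is $P_2$-invariant, by (a).

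The same space $\sigma'$ is obtained by applying (a) to $Z\subset P_1$ and the submodule $\omega\otimes\calM'$ for $LN$. Indeed, an element of $\omega\otimes\calM$ lies in $\omega\otimes\calM'$ precisely when its values, in the model of $\omega$ given by $D/Z$, lie in $\calM'$. Hence $\sigma'$ is $P_1$-invariant. The groups $P_1$ and $P_2$ generate $G$.
\end{proof}

\subsection{}
The \emph{spectrum} of $\sigma$ is the support of $\calM$ with respect to the abelian group $U_{01**}\times U_{-1000}$. It is a closed $R$-invariant subset of $J\times F$. We say that $\sigma$ is \emph{singular} if its spectrum is contained in $\Sigma_3$. The \emph{rank} of $\sigma$ is then the least $r$ such that the spectrum is contained in $\Sigma_r$. We write $\sigma_o$ for the fiber of $\calM$ at $o=(T,d)$. In the smooth setting this is the twisted Jacquet module for the character $(1,0,T,d)$ of $N^s$, so the definition agrees with that in the introduction.

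If $\sigma$ has rank one then $U_{-1000}$ and $U_{01**}$ act trivially on $\calM$, and so does the normal subgroup of $\tilde L$ generated by $U_{01**}$. If $C=F$ this is impossible, since $\tilde L$ is then the metaplectic group and $\calM$ is genuine. In the other cases every subspace of $\calM$ satisfies the hypothesis of Proposition \ref{P:glue}. Hence an irreducible $\sigma$ of rank one has $\calM=\bbC$. By applying the proposition to the diagonal in $\calM(\sigma_1\oplus\sigma_2)$, we see that there is at most one such $\sigma$. It exists, and it is the \emph{minimal representation}: an irreducible unitary representation whose restriction to $P_1$ is induced from the Weil representation of $LN$, see \cite{KzS}, \cite{GW}, \cite{To} and \cite{GS05}.

\subsection{}\label{S:model}
Let $C'\in\calE_r$, and let $\Vmin$ be the minimal representation of $H$, or its space of smooth vectors in the smooth setting. It extends uniquely to $H\rtimes A$ so that $A$ acts trivially on the one-dimensional Fourier--Jacobi module of $H$. The analogue of $X$ for $H$ is $X'=X\times J^\perp$. Thus $\Vmin$ is realized by functions on $X'$, and $A$ acts linearly on the factor $J^\perp$. Formula \eqref{E:translate} for $H$, with $(T,d)=(0,0)$, gives the following description of the restriction to $G$.

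\begin{lemma}\label{L:model}
We have $\calM(\Vmin|_G)=\calS(J^\perp)$. The groups $A$ and $\SL_3(C)$ act through their actions on $J^\perp$, and $U_{01**}\times U_{-1000}$ acts at the point $x$ by the character $o(x)$. \qed
\end{lemma}

\section{The classification}

\subsection{}
The key result is the following theorem. It is proved in Section \ref{S:heis}.

\begin{thm}\label{T:key}
Let $\sigma$ be a singular $G$-module, in either setting.
\begin{enumerate}[(i)]
\item If $\sigma$ has rank three then $C=F$, and the spectrum meets $\calO_3$.
\item Let $r=2$, or let $r=3$ and $C=F$. Assume that $\sigma$ has rank at most $r$. For each $o$ in a set of representatives of the $R$-orbits in $\calO_r$, let $\tau_o\subset\sigma_o$ be an $A_o$-submodule. Then there is a $G$-submodule $\sigma'\subset\sigma$ such that $\sigma'_o=\tau_o$ for all $o$.
\end{enumerate}
\end{thm}

\begin{cor}\label{C:unique}
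Let $\sigma$ be irreducible and singular, of rank $r\geq2$. Then $\sigma_o\neq0$ for exactly one $R$-orbit in $\calO_r$. The $A_o$-module $\sigma_o$ is irreducible, and it determines $\sigma$.
\end{cor}

\begin{proof}
Some $\sigma_o$ is non-zero, by the definition of rank if $r=2$, and by part (i) if $r=3$. If two fibers were non-zero, or if one were reducible, part (ii) would give a proper non-zero submodule of $\sigma$. Suppose that $\sigma_1$ and $\sigma_2$ have isomorphic fibers at $o$. Apply part (ii) to $\sigma_1\oplus\sigma_2$ and the graph of an isomorphism. We obtain a submodule different from $0$, $\sigma_1$, $\sigma_2$ and $\sigma_1\oplus\sigma_2$. Hence $\sigma_1\cong\sigma_2$.
\end{proof}

If $\dim C=8$ then $A_o$ is trivial, and we have the following consequence.

\begin{cor}
Let $G$ be of the type $\bfE_8$. In either setting, an irreducible singular module is trivial, minimal, or of rank two. There is at most one of rank two if $G$ is split, and there are at most two if $G$ is the real form of real rank four. \qed
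\end{cor}

\subsection{}
From now on $C$ is associative. Let $C'\in\calE_r$, let $\tau$ be a unitary representation of $A$, and let $\Vmin^\infty$ be the space of smooth vectors. Consider the $G$-invariant hermitian form on $\Vmin^\infty\otimes\tau$ given by
\begin{equation}\label{E:form}
(f\otimes v,f'\otimes v')=\int_A\langle af,f'\rangle\langle av,v'\rangle\,da.
\end{equation}
The next proposition is proved in Section \ref{S:coeff}.

\begin{prop}\label{P:positive}
The integral \eqref{E:form} converges absolutely, and the form is positive semi-definite. The associated Hilbert space $\vartheta(\tau)$ is a unitary representation of $G$. It has no non-zero $Z$-fixed vectors, its Fourier--Jacobi module is carried by $\calO(C')$, and its fiber at $o$ is $\tau$.
\end{prop}

\begin{thm}\label{T:unitary}
Let $G$ be of the type $\bfF_4$, $\bfE_6$ or $\bfE_7$, over a real or $p$-adic field, and let $r=2$ or $3$. Then $(C',\tau)\mapsto\vartheta(\tau)$ is a bijection from the set of pairs, where $C'\in\calE_r$ and $\tau$ is in the unitary dual of $A$, onto the set of irreducible unitary singular representations of $G$ of rank $r$.
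\end{thm}

\begin{proof}
By Proposition \ref{P:positive}, a submodule of $\vartheta(\tau)$ is determined by its fiber at $o$. So $\vartheta(\tau)$ is irreducible if $\tau$ is, and it has rank $r$. The map is injective because the spectrum and the fiber recover $C'$ and $\tau$. It is surjective by Corollary \ref{C:unique} and Lemma \ref{L:bundle}.
\end{proof}

\begin{cor}
As a unitary representation of $A\times G$, $\Vmin$ is the direct integral of the irreducible representations $\bar\tau\otimes\vartheta(\tau)$ with respect to the Plancherel measure of $A$.
\end{cor}

\begin{proof}
Both representations are carried by $X\times\calO(C')$. Their fibers at $o$ are isomorphic to $L^2(A)$, as $A\times A_o$-modules, by Lemmas \ref{L:bundle} and \ref{L:model}. Theorem \ref{T:key}, applied to the graph of this isomorphism, shows that the induced unitary operator commutes with $G$. It clearly commutes with $A$.
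\end{proof}

\subsection{}
Now let $F$ be $p$-adic. For a smooth representation $\tau$ of $A$ put
\[
\Theta(\tau)=(\Vmin\otimes\tau)_A.
\]
If $\tau$ is irreducible, this is the big theta lift of its contragredient. By Lemma \ref{L:model}, the Fourier--Jacobi module of $\Theta(\tau)$ is $(\calS(J^\perp)\otimes\tau)_A$. By Lemma \ref{L:bundle}, its support is contained in the closure of $\calO(C')$, and
\begin{equation}\label{E:fiber}
\Theta(\tau)_o\cong(\calS(A)\otimes\tau)_A\cong\tau .
\end{equation}

\begin{thm}\label{T:smooth}
Let $G$ be a $p$-adic group of the type $\bfF_4$, $\bfE_6$ or $\bfE_7$, and let $r=2$ or $3$.
\begin{enumerate}[(i)]
\item If $C'\in\calE_r$ and $\tau$ is irreducible, then $\Theta(\tau)$ has exactly one irreducible subquotient $\theta(\tau)$ of rank $r$, and it occurs once.
\item The map $(C',\tau)\mapsto\theta(\tau)$ is a bijection onto the set of irreducible smooth singular representations of $G$ of rank $r$.
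\item The representation $\theta(\tau)$ is unitarizable if and only if $\tau$ is. In this case it is a quotient of $\Theta(\tau)$, and its completion is $\vartheta(\tau)$.
\end{enumerate}
\end{thm}

\begin{proof}
Choose a non-zero $u\in\Theta(\tau)$ which is supported on $X$, and all of whose values are supported on $\calO(C')$. Every submodule with a non-zero fiber at $o$ has the full fiber $\tau$, and hence contains $u$. Therefore an irreducible quotient of the module generated by $u$ has a non-zero fiber at $o$. Since the fiber is an exact functor, (i) follows from \eqref{E:fiber}, and $\theta(\tau)_o\cong\tau$. Part (ii) now follows from Corollary \ref{C:unique}.

For an irreducible unitary representation, the Fourier--Jacobi module of the space of smooth vectors is dense in the unitary Fourier--Jacobi module. So the spectrum is the same in the two settings. If $\tau$ is unitary, the form \eqref{E:form} gives a non-zero map from $\Theta(\tau)$ to the space of smooth vectors of $\vartheta(\tau)$. This space is irreducible of rank $r$, so it is $\theta(\tau)$. Conversely, if $\theta(\tau)$ is unitarizable then its completion is $\vartheta(\tau')$ for a unitary $\tau'$, by Theorem \ref{T:unitary}. Then $\theta(\tau)\cong\theta(\tau')$, and $\tau\cong\tau'$ by (ii).
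\end{proof}

The argument is not limited to irreducible modules.

\begin{cor}
In the situation of Theorem \ref{T:smooth}, consider the category of smooth singular $G$-modules of rank at most $r$. Its quotient by the Serre subcategory of modules of smaller rank is equivalent to the product, over $C'\in\calE_r$, of the categories of smooth $A$-modules.
\end{cor}

\begin{proof}
The functor $\sigma\mapsto(\sigma_o)_o$ is exact, and its kernel consists of the modules of smaller rank. It is essentially surjective by \eqref{E:fiber}. The graph of a morphism between the fibers of $\sigma_1$ and $\sigma_2$ comes from a submodule of $\sigma_1\oplus\sigma_2$. That submodule projects isomorphically onto $\sigma_1$ in the quotient category, so the induced functor is full.
\end{proof}

\subsection{}
Finally, let $k$ be a number field with the ring of ad\`eles $\bbA$, and let $G$ be the group attached to an arbitrary composition algebra $C$ over $k$. The following theorem is proved in Section \ref{S:global}.

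\begin{thm}\label{T:global}
Let $\sigma=\otimes\sigma_v$ be an irreducible subrepresentation of the space of automorphic forms on $G$. If $\sigma_v$ is singular at one finite place, then it is singular, of the same rank $r$, at all finite places.

Assume that $r\geq2$ and that $C$ is associative. Then there is a composition algebra $C'\supset C$ over $k$, and there are irreducible representations $\tau_v$ of $A(k_v)$, such that $\sigma_v\cong\theta(\tau_v)$ at every finite place. The representation $\otimes_{v<\infty}\tau_v$ occurs in the space of smooth functions of moderate growth on $A(k)\backslash A(\bbA)$.
\end{thm}

\section{Two Heisenberg groups}\label{S:heis}

In this section we prove Theorem \ref{T:key}. The algebra $C$ is arbitrary, and we work in either setting.

\subsection{}
Let $r=2$ or $3$, and let $\sigma$ be a singular module of rank at most $r$. Let $t$ be an invertible hermitian matrix of size $r-1$. We regard $t$ as the upper left block of $T$, that is, as a character of $U_{0122}$ if $r=2$, and of $U_{012*}$ if $r=3$. Let $\calM_t$ be the fiber of $\calM$ at $t$. A point of $\Sigma_r$ above $t$ is determined by
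\[
z=(T_{12},T_{13})\ \text{ if } r=2,\qquad z=(T_{13},T_{23},d)\ \text{ if } r=3.
\]
Let $\calZ$ be the vector space of all $z$. At such a point $T_{33}=Q(z)$, for a quadratic form $Q$ depending on $t$. Indeed, if $r=2$ then $T_{33}=n(T_{13})/t$. If $r=3$ then $\det T$ is the sum of $T_{33}\det t$ and a quadratic form in $(T_{13},T_{23})$, while $4\det T=-d^2$.

Let $U=U_{0001}U_{0011}$ if $r=2$, and $U=U_{0010}U_{0011}$ if $r=3$. This subgroup of $R$ fixes $t$. Let $S\subset\tilde L$ be generated by $U_{\alpha_2}$ and $U_{-\alpha_2}$. It covers a group $\SL_2(F)$, and it also fixes $t$.

\begin{prop}\label{P:weil}
There is a decomposition $\calM_t=\calS(\calZ)\otimes\calF$, in which the variable of the first factor is $z$, such that $U$ and $S$ act on the first factor only. If $r=3$ and $C\neq F$ then $\calF=0$.
\end{prop}

\begin{proof}
We first produce a Heisenberg group acting on $\calM_t$, normalized by $S$ and containing $U$. It will have a Lagrangian subspace which is fixed pointwise by $U_{\alpha_2}$, and whose space of characters is $\calZ$.

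\smallskip
\noindent\underline{Case $r=2$}: We take the unipotent radical $U\,U_{0111}U_{0121}U_{0122}$ of the Heisenberg parabolic subgroup of $L$. Its center acts by $t\neq0$. The Lagrangian is $U_{0111}U_{0121}$.

\smallskip
\noindent\underline{Case $r=3$}: The group $U\,U_{011*}U_{012*}$ acts on $\calM_t$ through a Heisenberg group, since $t$ is invertible. Its symplectic space is $F^2\otimes C^2$, where $S$ acts on $F^2$. This accounts for $T_{13}$ and $T_{23}$. It remains to find an operator conjugate to $d$.

Let $D_3=U_{123*}U_{1242}U_{1342}Z$. This subgroup of $D$ is normal in $P_3$. Let $\calV$ be the fiber of $\sigma$ at the restriction of $\psi_D$ to $D_3$. The subspace $D_3/Z$ of $N/Z$ is isotropic and $S$-invariant. Its orthogonal complement, modulo itself, is
\[
U_{112*}U_{122*}\cong F^2\otimes J_2,
\]
where $J_2\subset J$ is the space of upper left $2\times2$ blocks. Therefore
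\[
\calV=\calS(J_2)\otimes\calM,
\]
and $\SL_2(F)$ acts by the tensor product of the Weil representation and the action of $S$ on $\calM$. The group $U_{-1000}U_{-1100}$ also acts on $\calV$. It is abelian, and it is isomorphic to $F^2$ as a module for $\SL_2(F)$. We write its elements as $u(v)$, $v\in F^2$, so that $U_{-1000}$ corresponds to the line $Fe_1$.

If $b\in J_2$ then $\det b=0$, and the only non-zero entry of $b^\#$ is the $2\times2$ determinant $\det_2b$, in the lower right corner. We now read off three facts from \eqref{E:translate}.

First, $U_{012*}$ acts on $\calV$ through the factor $\calM$ only. It commutes with $u(v)$ and $\SL_2(F)$, so these act on $\calV_t=\calS(J_2)\otimes\calM_t$. Second, $U_{\alpha_2}$ acts on $\calS(J_2)$ through $\det_2b$. Hence the symplectic form on $F^2\otimes J_2$ is $\langle v,v'\rangle(b,b')$, where $(b,b)$ is a non-zero multiple of $\det_2b$. Third, $u(se_1)$ acts on $\calV_t$ by
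\[
\psi(s\langle t,b\rangle)\otimes\psi(sd).
\]
Write $\langle t,b\rangle=(Y,b)$. The matrix $Y$ is proportional to the adjugate of $t$, so $(Y,Y)\neq0$. Let $h$ denote the Heisenberg operators on $\calS(J_2)$. With a suitable choice of signs, we have
\begin{equation}\label{E:split}
u(v)=h(v\otimes Y)\otimes\phi(v)
\end{equation}
for $v=se_1$, where $\phi(se_1)=\psi(sd)$. Conjugating by $\SL_2(F)$, we obtain \eqref{E:split} for all $v\in F^2$, with operators $\phi(v)$ on $\calM_t$ that are permuted by $S$ according to its action on $F^2$. Since $u(v)u(v')=u(v+v')$, it follows that
\[
\phi(v)\phi(v')=\psi\bigl(-\tfrac12\langle v,v'\rangle(Y,Y)\bigr)\,\phi(v+v').
\]
Thus the operators $\phi(v)$ generate a three-dimensional Heisenberg group with a non-trivial central character.

The group $U_{-1000}$ commutes with $U$ and $U_{011*}$, since no sum of the corresponding roots is a root. By $S$-invariance, all $\phi(v)$ commute with the first Heisenberg group. Together we obtain a Heisenberg group with the symplectic space $F^2\otimes(C^2\oplus F)$. The required Lagrangian is $e_1\otimes(C^2\oplus F)$, which comes from $U_{011*}U_{-1000}$.

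\smallskip
In both cases (b) gives $\calM_t=\calS(\calZ)\otimes\calF$, and $S$ acts on both factors, after passing to a cover. The element $s\in U_{\alpha_2}$ acts on $\calS(\calZ)$ by $\psi(sQ'(z))$, for a quadratic form $Q'$. It acts on $\calM_t$ by $\psi(sT_{33})=\psi(sQ(z))$, because the spectrum lies in $\Sigma_r$. So its action on $\calF$ is the scalar $\psi(s(Q-Q')(z))$, for every $z$. Taking $z=0$, we find that $U_{\alpha_2}$ acts trivially on $\calF$. The same is then true for its conjugate $U_{-\alpha_2}$. Hence $S$ acts on the first factor only.

Finally, let $r=3$. We have shown that the linear group $\SL_2(F)$ acts on
\[
\calV_t=\calS(J_2\oplus C^2\oplus F)\otimes\calF
\]
by the Weil representation on the first factor and trivially on the second. The quadratic space in the first factor has the dimension $3\dim C+3$. If $C\neq F$ this is odd, so $\calF=0$.
\end{proof}

\subsection{Proof of Theorem \ref{T:key}}
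If $\sigma$ has rank three, its spectrum contains a point with $T^\#\neq0$. Since the spectrum is $R$-invariant, $\calM_t\neq0$ for some invertible $2\times2$ matrix $t$. By Proposition \ref{P:weil}, $C=F$ and all values of $d$ occur above $t$. This proves (i).

We turn to (ii). We claim that $\tau_o$ is invariant under $R_o$. If $r=3$ then $R_o=A_o$. Let $r=2$ and $o=(\lambda E_{11},0)$. Then $\sigma_o$ is the value of $\calM_\lambda=\calS(\calZ)\otimes\calF$ at $z=0$. The group $L_2$ normalizes the Heisenberg group and is generated by the conjugates of $U_{\alpha_2}$. Hence it acts trivially on $\calF$, and $R\cap L_2$ acts on $\sigma_o$ by scalars. The cocharacters $\alpha_3^\vee$ and $\alpha_2^\vee$ of $R\cap L_2$ act non-trivially on $U_{-0001}$ and $U_{-0011}$, respectively. So these two groups consist of commutators with elements acting by scalars, and they act trivially on $\sigma_o$. The claim now follows from Lemma \ref{L:orbits}.

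The group $R$ therefore transports the subspaces $\tau_o$ to all fibers over $\calO_r$. Let $\calM'\subset\calM$ consist of the vectors whose values over $\calO_r$ lie in these subspaces. By (a), $\calM'$ has the fibers $\tau_o$, and it is invariant under $R$, $U_{01**}$ and $U_{-1000}$.

We claim that $\calM'$ is also invariant under $S$. By (a), membership in $\calM'$ can be tested at the points of $\calO_r$ whose upper left block $t$ is invertible. Fix $t$. The points of $\calO_r$ above $t$ correspond to all $z\in\calZ$ if $r=2$, and to those with $d\neq0$ if $r=3$. At each of them we are given a subspace $\calF_z\subset\calF$.

If $r=2$, the group $U$ permutes these points transitively. If $r=3$, the same is true for the group generated by $U$ and $\alpha_2^\vee(F^\times)$, since the latter rescales $d$. These are subgroups of $R$, and they act on $\calM_t$ through the first factor only, by Proposition \ref{P:weil}. Hence $\calF_z$ is a subspace $\calF'_t$ independent of $z$. Thus a vector belongs to $\calM'$ if and only if its value at $t$ lies in
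\[
\calS(\calZ)\otimes\calF'_t
\]
for all invertible $t$, or for almost all $t$ in the unitary setting. This condition is $S$-invariant, by Proposition \ref{P:weil}, and the claim is proved.

The group $\tilde L$ is generated by $S$ and the inverse image of $L\cap P_2$. So $\calM'$ satisfies the hypothesis of Proposition \ref{P:glue}, which provides the required submodule. \qed

\section{Integrating matrix coefficients}\label{S:coeff}

In this section we prove Proposition \ref{P:positive}.

\subsection{}
The estimates in this subsection are trivial if $A$ is compact. Otherwise $H$ is split, and $A$ is $\GL_1$ or $\PGL_2$ in the adjoint group of the type $\bfE_7$, or $\SL_2$ in $\bfE_8$. Let $\mu$ generate the cocharacter lattice of a maximal split torus of $A$. It is conjugate to the last fundamental coweight of $H$. Let $K$ be a maximal compact subgroup of $A$ giving a Cartan decomposition, and put $\|a\|=\max(|s|,|s|^{-1})$ for $a\in K\mu(s)K$. The function $\|a\|^{-c}$ is integrable on $A$ if $c>\kappa$, where $\kappa$ is given below. Let $\omega_b$ be the fundamental weight of $H$ attached to the branching vertex, and let $m=\langle\omega_b,\mu\rangle$.
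\[
\begin{array}{c||c|c|c}
A&\GL_1&\PGL_2&\SL_2\\ \hline
\kappa&0&1&2\\
m&3&3&6
\end{array}
\]

\begin{lemma}\label{L:bound}
Let $f,f'\in\Vmin^\infty$ and $\epsilon>0$. There is a constant $c$ such that $|\langle azf,f'\rangle|\leq c\,\|a\|^{-m+\epsilon}$ for all $a\in A$ and $z\in Z$.
\end{lemma}

\begin{proof}
The representation $\Vmin$ is the spherical quotient of the principal series with the parameter $\rho-\omega_b$, see \cite{KzS} and \cite{LS06}. Hence the matrix coefficients of smooth vectors are bounded by multiples of the spherical function $\Phi$ with this parameter. For $\xi$ in the real span of the cocharacters, let $|\xi|$ be the maximum of $\langle w\omega_b,\xi\rangle$ over the Weyl group. If $h$ is in the split torus and $\xi=\log|h|$, then $\Phi(h)$ is bounded by a multiple of $e^{-(1-\delta)|\xi|}$, for any $\delta>0$. This is the estimate of \cite[Section 3.1]{LS19}.

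Let $\gamma$ be the root $2342$. The corresponding $\SL_2$ contains $Z$ and commutes with $A$. So, up to left and right factors in a fixed compact set, $az$ has the form $\mu(s)\gamma^\vee(s')$. The reflection in $\gamma$ fixes $\mu$ and negates $\gamma^\vee$. Since $|\cdot|$ is convex and Weyl invariant, $|\xi+\xi'|\geq|\xi|$ for $\xi\in\bbR\mu$ and $\xi'\in\bbR\gamma^\vee$. The lemma follows.
\end{proof}

Since $m>\kappa$, the integral \eqref{E:form} converges absolutely. The bound by $\Phi$ also shows that $(gu,u')$ is a continuous function of $g\in G$. Moreover, for $u\in\Vmin^\infty\otimes\tau$, the function $z\mapsto(zu,u)$ is bounded on $Z$ and tends to $0$ at infinity. This follows from Lemma \ref{L:bound} and dominated convergence, because the matrix coefficients of $\Vmin$ vanish at infinity \cite{HM}.

\subsection{}
We use the model $\Vmin=L^2(X')$ of Section \ref{S:model}. Let $y$ be the coordinate on $X'$ given by restriction to $Z$. A smooth vector is a smooth function on $X'$. In any region $|y|\geq\epsilon$ it is rapidly decreasing if $F=\bbR$, and compactly supported if $F$ is $p$-adic. Smooth vectors are preserved under multiplication by Schwartz functions on the dual of the group $D$ of $H$. It follows that $C_c^\infty(X')\subset\Vmin^\infty$.

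Let $\Vmin_0$ be the space of smooth vectors that vanish for small $|y|$. If $A$ is not compact then $\mu$ acts on $J^\perp$ with $m$ weights equal to $1$, with $m$ weights equal to $-1$, and with all other weights $0$. Hence, for $f,f'\in\Vmin_0$,
\[
\int_{X'}|f(a^{-1}x)f'(x)|\,dx\leq c\,\|a\|^{-m}.
\]
So Fubini's theorem applies. For $u=\sum f_i\otimes v_i$ in $\Vmin_0\otimes\tau$, let
\[
\Psi_u(x)=\sum_i\int_Af_i(a^{-1}x)\,av_i\,da .
\]
By Lemma \ref{L:bundle}, $A$ acts freely and properly on an open subset of $X'$ of full measure. We obtain
\begin{equation}\label{E:square}
(u,u)=\int_{A\backslash X'}\|\Psi_u(x)\|^2\,dx\geq0.
\end{equation}

Now let $u\in\Vmin^\infty\otimes\tau$ be arbitrary. Choose a Schwartz function $\eta$ on $Z\cong F$ whose Fourier transform is $1$ near $0$. Put $\eta_s(z)=|s|\eta(sz)$, and let $u_s$ be the result of applying $\eta_s$ to $u$. Then $u-u_s\in\Vmin_0\otimes\tau$. The numbers $(u_s,u)$ and $(u_s,u_s)$ are the integrals of $(zu,u)$ against dilates of two fixed integrable functions. Since $(zu,u)$ is bounded and vanishes at infinity, both tend to $0$ as $s\to0$. Therefore
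\[
(u,u)=\lim_{s\to0}(u-u_s,u-u_s)\geq0,
\]
and $\Vmin_0\otimes\tau$ is dense in the Hilbert space $\vartheta(\tau)$.

By \eqref{E:square}, $u\mapsto\Psi_u$ embeds $\vartheta(\tau)$ in the space of square integrable $A$-equivariant functions from $X'$ to $\tau$. It is onto, as we see by using functions with compact support in the free locus. The group $P_2$ acts on $L^2(X')$ by point transformations and multipliers, both commuting with $A$. So it acts on the functions $\Psi_u$ by the same formulas. Thus $\vartheta(\tau)$ is carried by $X$, and its Fourier--Jacobi module is the space of square integrable equivariant functions from $J^\perp$ to $\tau$. By Lemmas \ref{L:bundle} and \ref{L:model}, this module is carried by $\calO(C')$ and has the fiber $\tau$. This proves Proposition \ref{P:positive}. \qed

\section{Automorphic forms}\label{S:global}

In this section we prove Theorem \ref{T:global}. Fix a non-trivial character $\psi$ of $k\backslash\bbA$. For $o=(T,d)\in J(k)\times k$ and $\varphi\in\sigma$, let $\varphi_o$ be the Fourier coefficient of $\varphi$ along $N^s$ with respect to the character $(1,0,T,d)$. Let $\Lambda$ be the set of $o$ such that $\varphi_o\neq0$ for some $\varphi\in\sigma$. If $v$ is a finite place, the functional $\varphi\mapsto\varphi_o(1)$ factors through the fiber $(\sigma_v)_o$. Hence $\Lambda$ is contained in the spectrum of $\sigma_v$.

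\begin{lemma}\label{L:global}
Let $v$ be finite. If an open $R(k_v)$-invariant subset $\calU$ of $J(k_v)\times k_v$ meets the spectrum of $\sigma_v$, then it meets $\Lambda$.
\end{lemma}

\begin{proof}
Choose a non-zero $u\in\sigma_v$ which is supported on $X$, and all of whose values are supported on $\calU$. These properties are preserved by $P_{12}(k_v)$. Let $\varphi\in\sigma$ be a non-zero pure tensor with the $v$-component $u$. Let $g\in G(\bbA^v)$, where $\bbA^v$ is the ring of ad\`eles away from $v$.

Expand $\varphi(g)$ along $D$. The characters trivial on $Z$ contribute nothing, since $u$ is supported on $X$. The others are conjugate to $\psi_D$ under $P_{12}(k)$. Expanding further along $N^s/D$, we obtain
\[
\varphi(g)=\sum_p\sum_o\varphi_o(pg),
\]
where $p$ runs over a subset of $P_{12}(k)$. The terms with $o\notin\calU$ vanish by the choice of $u$. If $\calU$ does not meet $\Lambda$ then all terms vanish, and $\varphi$ is zero on $G(k)G(\bbA^v)$. This set is dense in $G(\bbA)$ by weak approximation, a contradiction.
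\end{proof}

Apply the lemma to the complement of $\Sigma_r$. It shows that the spectrum of $\sigma_v$ lies in $\Sigma_r$ if and only if $\Lambda$ does. The second condition is independent of $v$, and this proves the first assertion of the theorem.

Now let $r\geq2$, and let $C$ be associative. Apply the lemma to $\{T\neq0\}$ if $r=2$, and to $\{d\neq0\}$ if $r=3$, using Theorem \ref{T:key}(i). We obtain a point $o\in\Lambda\cap\calO_r$. The descriptions in Lemmas \ref{L:orbits} and \ref{L:bundle} are valid over $k$. So, after conjugating by $R(k)$, the point $o$ is our base point for an algebra $C'$ over $k$, and $A_o\cong A$. Put $\tau_v=(\sigma_v)_o$. It is non-zero, so by Corollary \ref{C:unique} and Theorem \ref{T:smooth} it is irreducible and $\sigma_v\cong\theta(\tau_v)$.

The restriction of $\varphi_o$ to $A_o(\bbA)$ is a smooth function of moderate growth, left invariant under $A_o(k)$. Fix an archimedean component of $\varphi$ for which this restriction is not always zero. The resulting map on $\otimes_{v<\infty}\sigma_v$ is equivariant for the finite adelic points of $A_o$. It factors through the irreducible representation $\otimes_{v<\infty}\tau_v$, where the restricted product is formed with the images of the spherical vectors. Hence it embeds this representation into the space of functions on $A(k)\backslash A(\bbA)$. This completes the proof of Theorem \ref{T:global}. \qed

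\begin{thebibliography}{MVW}

\bibitem[BZ]{BZ} I. N. Bernstein and A. V. Zelevinsky, {\em Representations of the group $GL(n,F)$ where $F$ is a non-archimedean local field.} Russian Math. Surveys {\bf 31} (1976), 1--68.

\bibitem[DS]{DS} A. Dvorsky and S. Sahi, {\em Tensor products of singular representations and an extension of the $\theta$-correspondence.} Selecta Math. {\bf 4} (1998), 11--29.

\bibitem[GS05]{GS05} W. T. Gan and G. Savin, {\em On minimal representations definitions and properties.} Represent. Theory {\bf 9} (2005), 46--93.

\bibitem[GS23]{GS23} W. T. Gan and G. Savin, {\em Howe duality and dichotomy for exceptional theta correspondences.} Invent. Math. {\bf 232} (2023), 1--78.

\bibitem[GW]{GW} B. Gross and N. Wallach, {\em On quaternionic discrete series representations, and their continuations.} J. reine angew. Math. {\bf 481} (1996), 73--123.

\bibitem[Ho81]{Ho81} R. Howe, {\em Automorphic forms of low rank.} Lecture Notes in Math. {\bf 880} (1981), 211--248.

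\bibitem[Ho82]{Ho82} R. Howe, {\em On a notion of rank for unitary representations of the classical groups.} Harmonic analysis and group representations, Liguori, Naples (1982), 223--331.

\bibitem[HM]{HM} R. Howe and C. Moore, {\em Asymptotic properties of unitary representations.} J. Funct. Anal. {\bf 32} (1979), 72--96.

\bibitem[JLS]{JLS} D. Jiang, B. Liu and G. Savin, {\em Raising nilpotent orbits in wave-front sets.} Represent. Theory {\bf 20} (2016), 419--450.

\bibitem[KaS]{KaS} E. Karasiewicz and G. Savin, {\em The dual pair $\mathrm{Aut}(C)\times F_4$ ($p$-adic case).} arXiv:2312.02853.

\bibitem[KzS]{KzS} D. Kazhdan and G. Savin, {\em The smallest representation of simply laced groups.} Israel Math. Conf. Proc. {\bf 2} (1990), 209--223.

\bibitem[KoS]{KoS} T. Kobayashi and G. Savin, {\em Global uniqueness of small representations.} Math. Z. {\bf 281} (2015), 215--239.

\bibitem[Li1]{Li1} J.-S. Li, {\em Singular unitary representations of classical groups.} Invent. Math. {\bf 97} (1989), 237--255.

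\bibitem[Li2]{Li2} J.-S. Li, {\em On the classification of irreducible low rank unitary representations of classical groups.} Compositio Math. {\bf 71} (1989), 29--48.

\bibitem[LS06]{LS06} H. Y. Loke and G. Savin, {\em Rank and matrix coefficients for simply laced groups.} J. reine angew. Math. {\bf 599} (2006), 201--216.

\bibitem[LS19]{LS19} H. Y. Loke and G. Savin, {\em Duality for spherical representations in exceptional theta correspondences.} Trans. Amer. Math. Soc. {\bf 371} (2019), 6359--6375.

\bibitem[LS26]{LS26} H. Y. Loke and G. Savin, {\em A finiteness result for split exceptional dual pairs.} arXiv:2610.38222.

\bibitem[Ma]{Ma} G. W. Mackey, {\em Unitary representations of group extensions I.} Acta Math. {\bf 99} (1958), 265--311.

\bibitem[MVW]{MVW} C. M\oe glin, M.-F. Vign\'eras and J.-L. Waldspurger, {\em Correspondances de Howe sur un corps $p$-adique.} Lecture Notes in Math. {\bf 1291} (1987).

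\bibitem[Sal]{Sal} H. Salmasian, {\em A notion of rank for unitary representations of reductive groups based on Kirillov's orbit method.} Duke Math. J. {\bf 136} (2007), 1--49.

\bibitem[Sa1]{Sa1} G. Savin, {\em Long-root $\mathrm{SL}_2$ dual pairs in split exceptional groups: Joint compact types and theta correspondence.} arXiv:2611.08716.

\bibitem[Sa2]{Sa2} G. Savin, {\em The split exceptional theta correspondence for $\mathrm{PGL}_2\times F_4$.} arXiv:2611.36739.

\bibitem[To]{To} P. Torasso, {\em M\'ethode des orbites de Kirillov--Duflo et repr\'esentations minimales des groupes simples sur un corps local de caract\'eristique nulle.} Duke Math. J. {\bf 90} (1997), 261--377.

\bibitem[We]{We} M. Weissman, {\em The Fourier--Jacobi map and small representations.} Represent. Theory {\bf 7} (2003), 275--299.

\end{thebibliography}
\end{document}
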